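# The square root of the inverse different is free: a proof without wild Gauss sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pickett and Vinatier proved that the square root of the inverse different of a weakly ramified Galois extension of odd degree is free over $\mathbb Z[G]$, under three hypotheses on the wild primes. We replace their analysis of these primes by one elementary congruence, and drop one of the hypotheses. In a separate section, a logarithmic version of the argument removes the other two. This proves Vinatier's conjecture.

## 1. Introduction

Let $N/F$ be a Galois extension of number fields of odd degree, with group $G$. Let $\mathcal A_{N/F}$ be the fractional ideal of $N$ whose square is the inverse different. The extension is *weakly ramified* if all its second ramification groups, in the lower numbering, are trivial.

**Known results.** Erez [E2] proved that $\mathcal A_{N/F}$ is locally free over $\mathcal O_F[G]$ exactly when $N/F$ is weakly ramified, and that it is free over $\mathbb Z[G]$ when $N/F$ is tame. Vinatier [V1] proved freeness when $F=\mathbb Q$ and the wild primes have abelian decomposition groups. Pickett and Vinatier [PV, Theorem 1] proved it when every wild prime $\wp$ of $F$ has abelian decomposition group, has cyclic inertia group, and is unramified over $\mathbb Q$.

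The proof in [PV] evaluates a norm resolvent and a wild Gauss sum exactly. It uses Lubin–Tate theory, Dwork's exponential, Pickett's self-dual bases and Hilbert symbols. The refinement by Bley, Burns and Hahn [BBH] depends on this computation, and I know of no earlier proof that avoids it. Other constructions of the local bases appear in [PT, G].

Freeness for all weakly ramified $N/F$ of odd degree is known as Vinatier's conjecture; see [V2] for $F=\mathbb Q$ and [K] for the general statement. Further evidence for it includes bounds on the order of the obstruction [V2, K] and families treated by computer [BBH].

**New results.** The following theorem contains that of Pickett and Vinatier. It has no hypothesis on the ramification of $F/\mathbb Q$.

> **Theorem A.** Let $N/F$ be weakly ramified of odd degree. Suppose that every wildly ramified prime has abelian decomposition group and cyclic inertia group. Then $\mathcal A_{N/F}$ is free over $\mathbb Z[G]$.

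The simplification comes from observing that the classical method needs only a few formal properties of Gauss sums. Minkowski's theorem supplies the global compatibility. At a wild prime we can therefore replace the Gauss sum by roots of unity chosen to fit. All that must be checked is that the resolvents of a generator of trace $1$ are congruent to $1$.

Section 2 makes this reduction, using the same classical results as [PV]. Section 3 is the whole wild part of the proof of Theorem A, and replaces Sections 3 and 4 of [PV]. It uses none of the four tools listed above and no wild Gauss sum. No result of [PV] is used anywhere.

Section 4, which is not needed for Theorem A, proves the conjecture.

> **Theorem B.** For every weakly ramified Galois extension $N/F$ of odd degree, $\mathcal A_{N/F}$ is free over $\mathbb Z[G]$.

## 2. Reduction to the wild primes

### Notation

For each prime $l$ fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_l$. Let $\Omega\supset\Omega_l\supset\Omega_l^0$ be the absolute Galois group of $\mathbb Q$ and its decomposition and inertia groups at $l$. Let $B_l$ be the maximal unramified extension of $\mathbb Q_l$, not completed, and let $W_l$ be its valuation ring. At a fixed prime $p$ we write $B$ and $W$. We write $\mathcal O\supset\mathfrak m$ for the valuation ring of $\overline{\mathbb Q}_p$ and its maximal ideal, $\sigma\in\Omega_p$ for a Frobenius lift, and $[a]$ for a Teichmüller representative.

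For a finite group $D$ with character ring $R_D$, put
$$H(D)=\operatorname{Hom}(R_D,\overline{\mathbb Q}^\times)\subset H_l(D)=\operatorname{Hom}(R_D,\overline{\mathbb Q}_l^\times).$$
For $x\in GL_n(\overline{\mathbb Q}_l[D])$, the function $\operatorname{Det}x\in H_l(D)$ sends a character to the determinant of $x$ in the corresponding representation. Put
$$U_l(D)=\operatorname{Det}(W_l[D]^\times).$$
Galois groups act on group rings through the coefficients, and on functions by $(\omega\theta)(\chi)=\omega(\theta(\omega^{-1}\chi))$. The map $\operatorname{Det}$ is equivariant. So $\Omega$ fixes the finite group $\operatorname{Det}D$, and $\Omega_l^0$ fixes $U_l(D)$, pointwise.

If $D\subset G$, restriction of characters turns functions on $R_D$ into functions on $R_G$, compatibly with $\operatorname{Det}$ and the Galois action. If $D$ is abelian, $\operatorname{Det}$ identifies $\overline{\mathbb Q}_l[D]^\times$ with $H_l(D)$.

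Let $K$ be finite over $k=\mathbb Q$ or $\mathbb Q_p$, and let $L/K$ be Galois with group $D$. For a normal basis generator $\alpha$, put
$$r(\alpha)=\sum_{g\in D}g(\alpha)g^{-1}\in L[D]^\times,\qquad \rho(\alpha)=\prod_s s\operatorname{Det}r(\alpha),$$
where the $s\in\operatorname{Gal}(\bar k/k)$ represent the embeddings of $K$. An automorphism $\omega$ fixing $K$ multiplies $r(\alpha)$ on the right by $\omega|_L$. Hence the *norm resolvent* $\rho(\alpha)$ is well defined modulo $\operatorname{Det}D$, and
$$\omega\rho(\alpha)/\rho(\alpha)\in\operatorname{Det}D\qquad\text{for all }\omega\in\operatorname{Gal}(\bar k/k).\tag{1}$$

### Quoted results

**(Q1) Local freeness** [E2, Theorem 1]. If $L/K$ is a weakly ramified extension of $p$-adic fields of odd degree, then $\mathcal A_{L/K}=\mathcal O_K[D]\alpha$ for some $\alpha$. We put $\rho_{L/K}=\rho(\alpha)$.

**(Q2) Fröhlich's criterion** [F, Theorems 1, 4, 19; E2, §3]. Let $N/F$ be weakly ramified of odd degree, with normal basis generator $b$. Put $\rho_l=\prod_{\wp\mid l}\rho_{N_{\mathfrak p}/F_\wp}\in H_l(G)$, with one $\mathfrak p$ chosen above each $\wp$. Then $\rho_l/\rho(b)$ is $\Omega_l$-invariant. If some $\Omega$-invariant $\delta\in H(G)$ satisfies
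$$\rho_l/\rho(b)\in\delta\cdot\operatorname{Det}(\mathbb Z_l[G]^\times)\quad\text{for all }l,$$
then $\mathcal A_{N/F}$ is free over $\mathbb Z[G]$.

(Up to $\operatorname{Det}G$, the function $\rho_l/\rho(b)$ is $\operatorname{Det}$ of the matrix expressing a $\mathbb Z_l[G]$-basis of $\mathcal A_{N/F}\otimes\mathbb Z_l$ in a fixed $\mathbb Q[G]$-basis of $N$. Since $|G|$ is odd, there is no archimedean condition and stably free modules are free.)

**(Q3) Taylor's fixed point theorem** [T1, Theorem 6]. One has $U_l(G)^{\Omega_l}=\operatorname{Det}(\mathbb Z_l[G]^\times)$.

**(Q4) Tame Gauss sums** [T1; F, Theorems 20B, 29–31]. Let $L/K$ be a tame Galois extension of $p$-adic fields, with $\mathcal O_L=\mathcal O_K[D]a$. Its modified Galois Gauss sum $\tau\in H(D)$ satisfies
$$\omega\tau/\tau\in\operatorname{Det}D\ \text{ for all }\omega\in\Omega,\qquad \tau\in U_l(D)\ \text{ for all }l\ne p.\tag{2}$$
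Moreover $\rho(a)/\tau\in\operatorname{Det}(\mathcal O_M[D]^\times)$ for some finite tame extension $M/B$.

**(Q5) Adams operations** [CNT; T2, Chapter 9]. Put $(\psi_2\chi)(g)=\chi(g^2)$ and $(\Psi\theta)(\chi)=\theta(\psi_2\chi)$. Then $\Psi U_l(D)\subset U_l(D)$.

### Admissible functions

**Definition.** A function $\theta\in H_p(D)$ is *admissible* if $\theta\in\tau\,U_p(D)$ for some $\tau\in H(D)$ satisfying (2).

Admissible functions form a group, and they remain admissible on any group containing $D$.

For a Galois extension $L/K$ of $p$-adic fields, put $K'=KB$ and $L'=LB$. Then $I=\operatorname{Gal}(L'/K')$ is the inertia subgroup of $D$. Let $f$ be the residue degree of $K/\mathbb Q_p$, and let the $\iota\in\Omega_p^0$ represent the $B$-embeddings of $K'$. The $\sigma^i\iota$ with $0\le i<f$ represent the embeddings of $K$. Write
$$\mathcal N\theta=\prod_{i,\iota}\sigma^i\iota\,\theta .$$

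**Lemma 1.** Suppose that $\alpha$ generates a fractional ideal $\mathfrak a$ of $L$ over $\mathcal O_K[D]$, and that $\beta$ generates $\mathfrak a\mathcal O_{L'}$ over $\mathcal O_{K'}[I]$. Then $\rho(\alpha)\in\mathcal N\operatorname{Det}r(\beta)\cdot U_p(D)$.

*Proof.* The $D$-module $\mathcal O_{K'}\otimes_{\mathcal O_K}\mathfrak a$ is induced from the $I$-module $\mathfrak a\mathcal O_{L'}$. Both $1\otimes\alpha$ and $(\beta,0,\dots,0)$ generate it, so $r(\alpha)=u\,r(\beta)$ with $u\in\mathcal O_{K'}[D]^\times$. It remains to note that, for any finite $M/B$ and any $u\in\mathcal O_M[D]^\times$,
$$N_{M/B}\operatorname{Det}u\in U_p(D).\tag{3}$$
Indeed, this norm is $\operatorname{Det}$ of the matrix of multiplication by $u$ on the free $W[D]$-module $\mathcal O_M[D]$. Since $W[D]$ is semilocal, $\operatorname{Det}GL_n(W[D])=U_p(D)$. ∎

**Proposition 2.** If $\rho_{N_{\mathfrak p}/F_\wp}$ is admissible for every ramified $\wp$, then $\mathcal A_{N/F}$ is free over $\mathbb Z[G]$.

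*Proof.* Let $\tau\in H(G)$ be the product of the functions that admissibility provides at the ramified primes. An unramified $\wp\mid l$ has norm resolvent in $U_l(G)$, by Lemma 1 with $\beta=1$. Hence $\rho_l/\tau\in U_l(G)$ for every $l$.

Put $\delta=\tau/\rho(b)$. By (1) and (2), the map $\omega\mapsto\omega\delta/\delta$ is a continuous homomorphism $\Omega\to\operatorname{Det}G$. It kills every $\Omega_l^0$, because $\delta\in(\rho_l/\rho(b))\,U_l(G)$. By Minkowski's theorem it is trivial, so $\delta$ is $\Omega$-invariant.

Thus $\rho_l/(\rho(b)\delta)=\rho_l/\tau$ is an $\Omega_l$-invariant element of $U_l(G)$. Apply (Q3) and (Q2). ∎

The next statement is Erez's treatment of the tame primes [E2], in our language.

**Proposition 3.** If $L/K$ is tame of odd degree, then $\rho_{L/K}$ is admissible.

*Proof.* In (Q4) put $m=[M:B]$, which is prime to $p$. As $M$ and $B$ have the same residue field, we can write $\theta=\rho(a)/\tau=\operatorname{Det}(x_0x^m)$ with $x_0\in W[D]^\times$ and $x\in1+\mathfrak m_M[D]$. By (1) and (2), $\omega\mapsto\omega\theta/\theta$ is a homomorphism on $\operatorname{Gal}(M/B)$, so it is killed by $m$. The values of $\operatorname{Det}x$ lie in $1+\mathfrak m$, which has no $m$-torsion. Hence $\operatorname{Det}x$ is invariant, and $\operatorname{Det}x^m=N_{M/B}\operatorname{Det}x$. By (3), $\rho(a)$ is admissible.

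So is $\Psi\rho(a)$, by (Q5), since $\Psi$ commutes with the Galois action and $\Psi\operatorname{Det}g=\operatorname{Det}g^2$.

Write $L'=K'(\varpi)$, where $e=|I|$ and $\varpi^e$ is a uniformiser of $K'$. The elements
$$\beta_0=\frac1e\sum_{0\le j<e}\varpi^j,\qquad \beta_1=\frac1e\sum_{|j|<e/2}\varpi^j$$
generate $\mathcal O_{L'}$ and $\mathcal A_{L'/K'}$. For $j$ in the respective range, the character $g\mapsto(g\varpi/\varpi)^j$ sends $r(\beta_i)$ to $\varpi^j$. It follows that $\operatorname{Det}r(\beta_1)=\Psi\operatorname{Det}r(\beta_0)/\operatorname{Det}r(\beta_0)$. By Lemma 1 and (Q5), $\rho_{L/K}\equiv\Psi\rho(a)/\rho(a)$ modulo $U_p(D)$. ∎

## 3. Proof of Theorem A

Let $L/K$ be a wildly and weakly ramified extension of $p$-adic fields of odd degree, with wild inertia group $P\subset I\subset D$. By [S1, IV §2], $P$ is elementary abelian and $I/P$ acts freely on $P\setminus\{1\}$.

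Put $E=L'^{P}$, with uniformiser $\pi$. Hilbert's formula gives $\mathcal A_{L'/E}=\pi^{-1}\mathfrak m_{L'}$. By (Q1) and unramified base change, this ideal is free over the local ring $\mathcal O_E[P]$. So its trace is $\mathcal A_{L'/E}\cap E=\mathcal O_E$, and its generators are exactly its elements of unit trace.

Call $x\in\overline{\mathbb Q}_p[P]$ *principal* if $\chi(x)\in1+\mathfrak m$ for every linear character $\chi$ of $P$.

Now assume that $D$ is abelian and $I$ is cyclic. Then $I=P=\langle h\rangle$ has order $p$, and $E=K'$. By Propositions 2 and 3, it suffices to prove that $\rho=\rho_{L/K}$ is admissible. Choose $\beta\in\mathcal A_{L'/K'}$ of trace $1$.

**Step 1: $r(\beta)$ is principal.** Let $\chi(h)=\eta$. Since $\sum_{j<p}S^jT^{p-1-j}\equiv(S-T)^{p-1}\pmod p$ and $p\beta\in\mathfrak m$, we have
$$\chi(r(\beta))=\sum_{j<p}\eta^{-j}h^j\beta\equiv\eta\sum_{i<p}\binom{p-1}{i}(1-\eta)^i\cdot(h-1)^{p-1-i}\beta\pmod{\mathfrak m}.$$
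Normalise the valuation $v$ on $L'$. Then $v(\beta)\ge1-p$, the operator $h-1$ raises $v$ by at least $1$, and $v(1-\eta)\ge p/(p-1)>1$. So the term $i=0$ is integral and all other terms lie in $\mathfrak m$. Therefore $\chi(r(\beta))\bmod\mathfrak m$ does not depend on $\chi$. For the trivial character it is $1$.

In particular $x=\mathcal Nr(\beta)\in\overline{\mathbb Q}_p[P]$ is principal.

**Step 2: roots of unity on which inertia acts in the same way.** By (1), $\omega\rho=\rho\,c(\omega)$ for a continuous homomorphism $c:\Omega_p\to D$. By Lemma 1, $\rho\in x\,W[D]^\times$. So for $\omega\in\Omega_p^0$ we have $c(\omega)=\omega x/x$, which lies in $P$.

By the local Kronecker–Weber theorem, $c|_{\Omega_p^0}$ factors through the cyclotomic character $\kappa:\Omega\to\mathbb Z_p^\times$. Write $\kappa(\omega)=[\kappa(\omega)](1+p\,m(\omega))$. Then there is $g\in P$ such that $c(\omega)=g^{m(\omega)}$ on $\Omega_p^0$.

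Let $\xi$ be a primitive $p^2$-th root of unity and $\zeta=\xi^p$. Define $t\in\overline{\mathbb Q}[P]$ by
$$\chi(t)=\xi^{[j]}\quad\text{whenever }\chi(g)=\zeta^j,\ j\in\mathbb F_p.$$
For every $\omega\in\Omega$ we get $\chi(\omega t)=\xi^{\kappa(\omega)[j/\kappa(\omega)]}=\xi^{[j]}\zeta^{jm(\omega)}$, that is, $\omega t=t\,g^{m(\omega)}$. By Fourier inversion, $t$ is a unit of $\mathbb Z[1/p,\xi][P]$. Hence $t$ satisfies (2).

**Step 3: conclusion.** The element $x/t$ is principal. It is fixed by $\Omega_p^0$, so it lies in $B[P]=B\times B(\zeta)$. In this decomposition,
$$W[P]=\{(w_0,w_1)\in W\times W[\zeta]:\ w_0\equiv w_1\bmod(\zeta-1)\}.\tag{4}$$
So $x/t\in W[P]^\times$, and $\rho\in t\,W[D]^\times$ is admissible. This proves Theorem A. ∎

**Remark.** The local identity [PV, Theorem 2] was not needed, but it also follows. There $K/\mathbb Q_p$ is unramified, $D=P$ has order $p$, and $p$ is a norm from $L$. Take $\beta\in L$ above, and define $t'$ by $\chi(t')=\tau_K^\star(\chi-\chi^2)$, the twisted modified Gauss sum of [PV].

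A nontrivial $\chi$ has conductor exponent $2$, so its Gauss sum is $p^f$ times a $p$-power root of unity [Ta, §1]. The modification multiplies it by a value of $\chi$. Hence $t'$ is principal.

Let $\omega\in\Omega_p$ correspond to $p^nu\in\mathbb Q_p^\times$ under reciprocity, with $u$ a unit. By the Galois action formulas [F, Theorems 20A, 20B], $\omega$ multiplies $\rho(\beta)$ by the Artin symbol $(p^nu,L/K)$, and $t'$ by $(u,L/K)^{-1}$. As $p$ is a norm, $\rho(\beta)t'$ is $\Omega_p$-invariant. By Step 1 and (4) it lies in $\mathbb Z_p[P]^\times$. As $K/\mathbb Q_p$ is unramified, it is the norm of some $w\in\mathcal O_K[P]^\times$. Then $\rho(w^{-1}\beta)\,t'=1$, which is the identity.

## 4. Proof of Theorem B

For larger $P$ we replace (4) by a logarithm, in the spirit of the group logarithm of Taylor and Oliver (see [T2]). The logarithm loses only $p$-power roots of unity, and these can be absorbed into $\tau$.

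Let $p$ be odd and $P$ an elementary abelian $p$-group. For principal $x$, define $\log x$ by $\chi(\log x)=\log\chi(x)$ for all linear $\chi$. This commutes with the Galois action and with automorphisms of $P$.

For $E$ finite over $B$, let $J_E$ be the augmentation ideal of $\mathcal O_E[P]$. If $x\in J_E$, then $x^p\in pJ_E$, so $x^n\in p^{\lfloor n/p\rfloor}J_E$. Hence
$$x^n/n\in J_E\ \ (n\ge1),\qquad x^n/n\in pJ_E\ \ (n>p).\tag{5}$$

**Lemma 4.** $J_B\subset\log(1+J_B)$.

*Proof.* It suffices to treat the additive generators $a(g-1)$, with $a\in W$ and $g\ne1$. So we may assume $P=\langle g\rangle$. The polynomial
$$\frac{(1+(\zeta-1)T)^p-\exp(pa(\zeta-1))}{p(\zeta-1)}\in W[\zeta][T]$$
reduces to $T-T^p-a$. By Hensel's lemma it has a root $w\in W[\zeta]$. By (4), the pair $(1,\,1+(\zeta-1)w)$ is an element of $1+J_B$. Its logarithm is $a(g-1)$. ∎

Write $\exp_{<p}(T)=\sum_{j<p}T^j/j!$. The next lemma takes the place of Step 1. The elements $X_i$ in its proof are familiar from Raynaud's description of $\mathbb F_q$-vector group schemes [R], and the formula is suggested by Dwork's splitting function.

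**Lemma 5.** Let $E$ be finite over $B$, with uniformiser $\pi$, and put $\lambda=p/\pi$. Let $M/E$ be weakly ramified with group $P$. Let $\beta\in\mathcal A_{M/E}=\pi^{-1}\mathfrak m_M$ have trace $1$, and put $r=r(\beta)$. Then there is $X\in J_B$, independent of $\beta$, such that
$$r^p\equiv\exp_{<p}(\lambda X)\pmod{pJ_E},\qquad X^p\equiv-p\,\sigma X\pmod{p^2J_B}.$$

*Proof.* The Galois action multiplies $r$ by elements of $P$, so $r^p\in E[P]$. Changing $\beta$ multiplies $r$ by an element of $1+J_E$, and hence $r^p$ by an element of $1+pJ_E$. So it suffices to treat one $\beta$. The statement also passes to subextensions, because projection to a quotient of $P$ sends $r(\beta)$ to $r(\operatorname{Tr}\beta)$.

*A standard extension.* The extension $M/E$ comes by unramified base change from a totally and weakly ramified abelian extension of a $p$-adic field containing $\pi$. Let $\mathbb F_q$, with $q=p^d$, be the residue field of that field. Let $\mathcal F$ be the Lubin–Tate group of $\pi T+T^q$, and $z$ a primitive $\pi^2$-division point. The conductor divides $\pi^2$, so $M\subset E(z)$ by local class field theory [S2, §§3–4].

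Put $z_1=\pi z+z^q$ and $y=z/z_1$. Then $z_1^{q-1}=-\pi$, whence
$$y^q-y=-1/\pi .$$
We have $\operatorname{Gal}(E(z)/E)=\mu_{q-1}\times\{h_a:a\in\mathbb F_q\}$. Here $\mu_{q-1}$ scales $z$ and $z_1$, while $h_a$ fixes $z_1$, satisfies $h_ah_b=h_{a+b}$, and sends $z$ to $\mathcal F(z,[a]z_1)$. So the maximal $p$-subextension is $E(y)$, which is weakly ramified. We may assume that $M=E(y)$ and $P=\{h_a\}$.

The uniformiser $1/y$ has minimal polynomial $T^q-\pi T^{q-1}+\pi$. We may therefore take
$$\beta=1/(\pi y)=1-y^{q-1}.$$

*Expansion of $r$.* We have $h_ay=y\,\Phi([a]/y)$, where $\Phi(T)=\mathcal F(z,zT)/z\in\mathcal O[[T]]$ is congruent to $1+T$ modulo $\mathfrak m$. Thus $\Phi(-T)^{q-1}\equiv\sum_{j<q}T^j$. Substituting in $r=\sum_ah_{-a}(\beta)h_a$ gives
$$r\equiv\sum_{n=0}^{q-1}b_n\,y^n\Delta_n\pmod{\mathfrak m[P]},\qquad b_n\in1+\mathfrak m,\tag{6}$$
where $\Delta_0=1$ and $\Delta_n=-\sum_a[a]^{q-1-n}h_a$ for $n>0$, with $0^0=1$.

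Modulo $p$, the polynomial $R(T)=\sum\Delta_nT^n$ equals $\sum_a(1-(T-a)^{q-1})h_a$, so $R(a)=h_a$ for $a\in\mathbb F_q$. Hence $R(S+T)\equiv R(S)R(T)$, since both sides have degree less than $q$ in each variable and they agree on $\mathbb F_q^2$. This says that $\Delta_m\Delta_n\equiv\binom{m+n}{m}\Delta_{m+n}$ for $m+n<q$. Put $X_i=\Delta_{p^i}$ for $0\le i<d$. For $n=\sum n_ip^i$ in base $p$, Lucas's congruence gives
$$\Delta_n\equiv\prod_iX_i^{n_i}/n_i!\pmod p.\tag{7}$$

*The element $X$.* Put $X=X_0=-\sum_{a\ne0}[a]^{-1}h_a\in J_B$. Then $X_i=\sigma^iX$ and $\sigma^dX=X$. For $u\in\mathbb F_q$, the character $h_a\mapsto\zeta^{\operatorname{Tr}(au)}$ sends $X_i$ to $\gamma[u]^{p^i}$, where
$$\gamma=-\sum_{a\ne0}[a]^{-1}\zeta^{\operatorname{Tr}a}\equiv-(\zeta-1)\sum_{a\ne0}a^{-1}\operatorname{Tr}a\equiv\zeta-1\pmod{(\zeta-1)^2}.$$
Therefore $X_i^p=\gamma^{p-1}\sigma X_i$. Comparing coefficients shows that $\gamma^{p-1}\in W$. Since $(\zeta-1)^{p-1}\equiv-p\pmod{p\mathfrak m}$, we get $\gamma^{p-1}\equiv-p\pmod{p^2}$. This proves the second congruence.

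*The $p$-th power.* Put $Y_i=y^{p^i}X_i$ and $Y^{(n)}=\prod_iY_i^{n_i}/n_i!$. Since $\pi y^q\equiv-1\pmod{\mathfrak m}$,
$$Y_i^p\equiv0\ \ (i<d-1),\qquad Y_{d-1}^p\equiv\lambda X\pmod{\lambda\mathfrak m[P]}.\tag{8}$$
In particular every $Y_i^p$ lies in $\mathcal O[P]$. So the ring $\Lambda=\mathcal O[P][Y_0,\dots,Y_{d-1}]$ is spanned over $\mathcal O[P]$ by the $Y^{(n)}$ with $n<q$, and
$$p\Lambda\subset py^{q-1}\mathcal O[P]\subset\lambda\mathfrak m[P].$$
By (6) and (7), $r=\sum_nb_nY^{(n)}+\sum_a\varepsilon_ah_a$ with $\varepsilon_a\in\mathfrak m$. The $p$-th power map is additive on $\Lambda/p\Lambda$, and $h_a^p=1$. So (8) gives
$$r^p\equiv\exp_{<p}(\lambda X)+\varepsilon\pmod{\lambda\mathfrak m[P]}$$
for a scalar $\varepsilon$. Taking augmentations shows that $\varepsilon\in\lambda\mathfrak m$. Thus $r^p-\exp_{<p}(\lambda X)$ has augmentation $0$ and coefficients in $E\cap\lambda\mathfrak m=p\mathcal O_E$. ∎

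It follows that $r^p$ is principal, and hence so is $r$. Differentiation shows that
$$\log\exp_{<p}(T)=T-T^p/p!+\sum_{n>p}a_nT^n/n\quad\text{with }a_n\in\mathbb Z_p.$$
So Lemma 5, (5) and Wilson's theorem give
$$\log r\equiv\frac{\lambda X-\lambda^p\sigma X}{p}\pmod{J_E}.\tag{9}$$
In particular $\log r\in\pi^{-1}J_E$.

**Proof of Theorem B.** Let $L/K$, $P\subset I\subset D$ and $E=L'^P$ be as at the start of Section 3, with no further hypothesis on $D$. By Propositions 2 and 3, it suffices to show that $\rho_{L/K}$ is admissible.

*Splitting off the tame part.* We use a product generator, as in [J]. By the Schur–Zassenhaus theorem, $I=P\rtimes C$, and all such complements $C$ are conjugate under $P$. Choose $\beta\in\mathcal A_{L'/E}$ of trace $1$. By averaging, we may assume that $C$ fixes $\beta$. Put $r=r(\beta)\in L'[P]$, and let $\alpha$ generate $\mathcal A_{E/K'}$ over $\mathcal O_{K'}[C]$.

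The conjugates $hc(\alpha\beta)=c(\alpha)h(\beta)$ span $\mathcal A_{E/K'}\mathcal A_{L'/E}=\mathcal A_{L'/K'}$, and $r(\alpha\beta)=r(\alpha)\,r$. By Lemma 1,
$$\rho_{L/K}\in\mathcal N\operatorname{Det}r(\alpha)\cdot\theta\cdot U_p(D),\qquad\text{where }\theta=\operatorname{Det}\mathcal Nr.\tag{10}$$

The first factor is admissible. If $C=1$, take $\alpha=1$. Otherwise let $\Gamma$ be the normaliser of $C$ in $D$. The Frattini argument gives $D=P\Gamma$. The group $\Gamma\cap P$ centralises $C$, so it is trivial. Thus $\Gamma\cong\operatorname{Gal}(L^P/K)$, with inertia group $C$, and Lemma 1 and Proposition 3 apply to $L^P/K$.

It remains to prove that $\theta$ is admissible. By (1), (2) and (10), we already know that
$$\omega\theta/\theta\in\operatorname{Det}D\qquad\text{for }\omega\in\Omega_p^0.\tag{11}$$

*The logarithm of $\theta$.* Write $Z\sim Z'$ if $\chi(Z)=\chi(Z')$ for all $\chi\in R_D$, extended linearly to $\overline{\mathbb Q}_p[D]$. This relation is Galois stable, and it holds between elements that are conjugate under $D$. Put
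$$Z=\log\mathcal Nr=\sum_{i,\iota}\sigma^i\iota\log r,$$
so that $\log\theta(\chi)=\chi(Z)$. We claim that $Z\sim Z_0$ for some $Z_0\in J_B$.

Suppose first that $E\ne B$. An element $c\in C$ fixes $\beta$, so its action on coefficients sends $r$ to $c^{-1}rc$. Hence $\log r\sim|C|^{-1}\operatorname{Tr}_{E/K'}\log r$, and
$$Z\sim|C|^{-1}\sum_{i<f}\sigma^i\operatorname{Tr}_{E/B}\log r.$$
Since $E/B$ is ramified, $\pi^{-1}$ lies in its inverse different. So the right side lies in $J_B$, by (9).

Suppose next that $E=B$, so that $K/\mathbb Q_p$ is unramified. Take $\pi=p$, so that $\lambda=1$. The sum then telescopes, by (9):
$$Z\equiv(X-\sigma^fX)/p\pmod{J_B}.$$
Put $\varphi=\sigma^f|_L\in D$. Then $\sigma^fr=\varphi^{-1}r(\sigma^f\beta)\varphi$, and $\sigma^f\beta$ is another generator of trace $1$. Lemma 5 gives
$$\exp_{<p}(\sigma^fX)\equiv\exp_{<p}(\varphi^{-1}X\varphi)\pmod{pJ_B}.$$
All $p$-th powers vanish in $J_B/pJ_B$, so the truncated logarithm inverts $\exp_{<p}$ there. Hence $\sigma^fX\equiv\varphi^{-1}X\varphi\pmod{pJ_B}$. Since $(X-\varphi^{-1}X\varphi)/p\sim0$, the claim follows in this case too.

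*Conclusion.* By Lemma 4, $Z_0=\log u$ with $u\in1+J_B\subset W[P]^\times$. Put $\tau=\theta/\operatorname{Det}u$. Its values lie in $1+\mathfrak m$ and have logarithm $0$, so they lie in $\mu_{p^\infty}$. They depend only on the restriction of the character to $P$.

As $\mu_{p^\infty}$ is divisible, $\tau$ extends from the image of $R_D$ in $R_P$ to a homomorphism $R_P\to\mu_{p^\infty}$. By Fourier inversion,
$$\tau=\operatorname{Det}t\quad\text{with }t\in\mathbb Z[1/p,\mu_{p^\infty}][P]^\times.$$
So $\tau\in U_l(D)$ for $l\ne p$, and $\Omega$ acts on $\tau$ through $\operatorname{Gal}(\mathbb Q(\mu_{p^\infty})/\mathbb Q)$. The inertia group $\Omega_p^0$ surjects onto this group, so (11) gives $\omega\tau/\tau\in\operatorname{Det}D$ for all $\omega\in\Omega$. Thus $\tau$ satisfies (2), and $\theta=\tau\operatorname{Det}u$ is admissible. ∎
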